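\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\Omega}
\newcommand{\Db}{\overline{\Omega}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\X}{\mathcal{X}}

\begin{document}

\title[Hypoellipticity of $\overline{\partial}$ and property (P)]
{Hypoellipticity of $\overline{\partial}$, property (P), and
compactness of the $\overline{\partial}$-Neumann operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundary of a smooth bounded pseudoconvex domain in
$\C^n$ has Catlin's property (P) if and only if $\db$ is hypoelliptic
up to the boundary: every square integrable $\db$-closed $(0,1)$-form
has a temperate primitive with the same singular support. In
particular, local regularity of the $\db$-Neumann operator, or
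smoothness of the Bergman kernel off the boundary diagonal, implies
property (P) and hence compactness. Under property (P), the primitive
can be taken in $L^p$ for all $p<2$, but in general not in $L^2$. We
also find the sharp quantitative form of property (P) that gives a
primitive in $L^2$.
\end{abstract}

\maketitle

\section{Introduction and results}

Throughout, $\D$ is a bounded pseudoconvex domain in $\C^n$, $n\geq2$,
with $C^\infty$ boundary, $\delta$ is the distance to $b\D$, and $N$
is the $\db$-Neumann operator on $(0,1)$-forms; see \cite{BS,CS} for
background. We write $L_\psi$ for the complex Hessian of a function
$\psi$. A compact set $X\subset\C^n$ has \emph{property (P)} if for
every $M$ there is a smooth function $\psi$ near $X$ with
$0\leq\psi\leq1$ and $L_\psi(W,\overline W)\geq M|W|^2$. Catlin
(\cite{C84}) proved that $N$ is compact when $b\D$ has this property.
Sibony (\cite{S2}) showed that the property is local and identified
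its potential theoretic meaning.

One would like to know which property of the $\db$-equation is
\emph{equivalent} to property (P). For a long time, compactness was
the natural candidate. The two are equivalent on locally convexifiable
domains (\cite{FS98,FS01}) and on complete Hartogs domains in $\C^2$
(\cite{CF}). Moreover, an analytic disc in the boundary, the simplest
obstruction to property (P), also obstructs compactness under suitable
nondegeneracy assumptions in the transverse directions (\cite{SS,D}).
However, Wang, Yuan, and Zhang (\cite{WYZ}) recently constructed a
domain in $\C^3$ with a disc in the boundary on which $N$ is compact.
We show here that the right property is hypoellipticity.

Call a function or form on $\D$ \emph{smooth at} $Q\in\Db$ if it is
$C^\infty$ on $U\cap\Db$ for some neighborhood $U$ of $Q$. The
remaining points of $\Db$ form its singular support. Hypoellipticity
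of $\db$ means that the equation $\db u=\alpha$, for a $\db$-closed
$(0,1)$-form $\alpha$, has a solution with the same singular support
as $\alpha$. Inside $\D$, this is automatic. At the boundary, it holds
for the canonical solution when there is a subelliptic estimate
(\cite{KN}), or even a superlogarithmic one (\cite{K02}). It fails
when the boundary contains a disc (\cite{C81,DP}) and, more generally,
when a compact subset of $b\D$ picks up plurisubharmonic hull in $b\D$
(\cite{C81}). Sibony (\cite{S1}) proved that such hulls are the only
obstruction in $L^2_{loc}(\D)$, where data and solutions may grow
arbitrarily fast at the boundary. His theorem does not produce
solutions in the spaces in which boundary value problems are usually
posed. For these, a wide gap has remained between the absence of hulls
and the superlogarithmic estimate.

Denote by $A(\D)$ the Bergman space, and set
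\[
L^2_\gamma=L^2(\D,\delta^\gamma dV),\qquad
L^{2-}=\bigcap_{\gamma>0}L^2_\gamma .
\]
By H\"older's inequality, $L^{2-}\subset L^p(\D)$ for all $p<2$. A
distribution on $\D$ is \emph{temperate} if it is the restriction of a
distribution on $\C^n$.

\begin{theorem}\label{main}
Let $\D$ be a smooth bounded pseudoconvex domain in $\C^n$, and let
$V$ be an open subset of $b\D$. The following are equivalent.
\begin{itemize}
\item[(i)] Every compact subset of $V$ has property (P).
\item[(ii)] For every $\db$-closed $\alpha\in L^2_{(0,1)}(\D)$, the
equation $\db u=\alpha$ has a solution $u\in L^{2-}$ that is smooth at
every point of $V$ at which $\alpha$ is smooth.
\item[(iii)] Statement (ii) holds with $u$ only required to be
temperate.
\item[(iv)] For every $Q\in V$, every neighborhood $U$ of $Q$, and
every $F\in A(\D)$, there is a holomorphic function $H$ on $\D$,
bounded by a constant times a power of $1/\delta$, such that $H-F$ is
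smooth at $Q$ and $H$ is smooth at every point of $V\setminus U$.
\end{itemize}
\end{theorem}

Taking $V=b\D$, we see that $\db$ is hypoelliptic in the class of
temperate distributions exactly when $b\D$ has property (P). Condition
(iv) says that boundary singularities of holomorphic functions can be
cut off. It leads to necessary conditions for the classical local
regularity theorems.

\begin{corollary}\label{cor}
Let $\D$ be a smooth bounded pseudoconvex domain in $\C^n$. Assume one
of the following:
\begin{itemize}
\item[(a)] for all $\alpha\in L^2_{(0,1)}(\D)$, $N\alpha$ is smooth
wherever $\alpha$ is;
\item[(b)] for all $f\in L^2(\D)$, the Bergman projection of $f$ is
smooth at every boundary point outside the support of $f$;
\item[(c)] the Bergman kernel is smooth on $\Db\times\Db$ minus the
boundary diagonal.
\end{itemize}
Then $b\D$ has property (P). Consequently, $N$ is compact.
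\end{corollary}

Statement (c) is the conclusion of Kerzman's theorem (\cite{Ke}).
Khanh and Zampieri (\cite{KZ}) obtained plurisubharmonic functions
with large Hessians from estimates for the $\db$-Neumann problem with
a sufficiently strong gain. Corollary \ref{cor} assumes no estimate.
Together with \cite{K02}, it shows that a superlogarithmic estimate
implies property (P).

\medskip

\emph{Remark 1.} \c Sahuto\u glu and Straube (\cite{SS}, Remark 2)
observed that compactness implies hypoellipticity in $L^2_{loc}(\D)$
when the Levi form never has more than one zero eigenvalue, and they
asked for a direct link between the two properties. By Theorem
\ref{main}, there is a link on all domains, in the opposite direction:
temperate hypoellipticity implies compactness. The converse holds on
locally convexifiable domains and on complete Hartogs domains in
$\C^2$, and it fails on the domain of \cite{WYZ}. Theorem \ref{main}
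also differs genuinely from Sibony's theorem. Matheos' domain in
$\C^2$ (\cite{M}) has no discs in the boundary, hence no hulls there
(\cite{C81}, Theorem 4), but it does not have property (P). On this
domain there is therefore a square integrable form that has primitives
with the correct singular support, none of which is temperate.

\medskip

The solution in (ii) just misses being square integrable. Our second
result shows that this loss is real, and determines how fast the
Hessians in property (P) must grow in order to rule it out. Set
$S_h=\{z\in\D:\delta(z)<h\}$.

\begin{theorem}\label{sharp}
Consider smooth bounded pseudoconvex domains $\D$ such that for all
small $h>0$ there is $\psi_h\in C^2(S_h)$ with $0\leq\psi_h\leq1$ and
$L_{\psi_h}(W,\overline W)\geq M(h)|W|^2$ on $S_h$.
\begin{itemize}
\item[(a)] If $M(h)/(\log\log(1/h))^2\to\infty$ as $h\to0$, then every
$\db$-closed $\alpha\in L^2_{(0,1)}(\D)$ has a primitive in $L^2(\D)$
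with the same singular support.
\item[(b)] There is a convex domain in $\C^2$ with property (P) and
with $M(h)=c(\log\log(1/h))^2$, $c>0$, on which the conclusion of (a)
fails.
\end{itemize}
\end{theorem}

For comparison, the corresponding condition for a superlogarithmic
estimate is $M(h)/(\log(1/h))^2\to\infty$. Allowing solutions other
than the canonical one thus gains an entire logarithm. We prove
Theorem \ref{main} and Corollary \ref{cor} in section 2, and Theorem
\ref{sharp} in section 3.

\medskip

\emph{Remark 2.} By Theorem \ref{sharp}(b), the converse of Corollary
\ref{cor} is false. We do not obtain a necessary and sufficient
condition for local regularity of $N$ itself, or for hypoellipticity
in $L^2$ without any loss. Nor do we treat forms of higher degree.

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

After a dilation, we may assume that $\delta<1$ on $\D$. By \cite{DF},
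there are $\eta>0$ and a continuous plurisubharmonic function $\rho$
on $\D$ with
\[
-1\leq\rho<0,\qquad C^{-1}\delta^\eta\leq-\rho\leq C\delta^\eta .
\]

Since $L^{2-}\subset L^1(\D)$, (ii) implies (iii). To see that (iii)
implies (iv), we use test forms of the kind that appear in
\cite{C81,DP}. Choose $\chi\in C_0^\infty(U)$ equal to $1$ near $Q$.
The form $\alpha=F\db\chi$ is $\db$-closed and square integrable, and
it vanishes near $Q$ and near the complement of $U$. Let $u$ be given
by (iii). Then $H=\chi F-u$ is holomorphic and has the required
smoothness properties. It is also temperate. By the mean value
property, $H(z)$ is the value of $H$ on a radial test function of
integral one supported in $B(z,\delta(z)/2)$. Hence
$|H|\leq C\delta^{-m}$ for some $m$.

The passage from (iv) to (i) rests on the following lemma. The point
is that each derivative of $H$ costs one power of $\delta$ everywhere,
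and this is also the rate at which the derivatives must grow at $Q$.

\begin{lemma}\label{peak}
Assume (iv). Let $X=\overline B\cap b\D\subset V$, where $B$ is a
sufficiently small ball centered at a point of $V$. For all $Q\in X$
and $\varepsilon>0$, there is a continuous plurisubharmonic function
$\lambda$ near $X$ with $-1\leq\lambda\leq0$ on $X$, $\lambda=-1$ on
$X\setminus B(Q,\varepsilon)$, and $\lambda(Q)\geq-\varepsilon$.
\end{lemma}

Let $\nu$ be the inner unit normal at the center of $B$. If $B$ and
$h_0<1$ are small, then $z+h\nu\in\D$ and $\delta(z+h\nu)\geq ch$ for
$z\in X$ and $0<h\leq h_0$. The Bergman kernel on the diagonal tends
to infinity at the boundary (for example by \cite{OT}). By the uniform
boundedness principle, there is thus $F\in A(\D)$ such that
$F(Q+h\nu)$ is unbounded as $h\to0$. Apply (iv) with
$U=B(Q,\varepsilon)$. We obtain $H$, with $|H|\leq C\delta^{-m}$, such
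that $H(Q+h\nu)$ is unbounded as well.

Set $D=\sum_j\nu_j\partial/\partial z_j$ and fix $k\geq1$. Cauchy's
estimates, and the smoothness of $H$ at the points of the compact set
$X\setminus U$, give a constant $C_k$ such that for $0<h\leq h_0$,
\begin{equation}\label{upper}
\begin{aligned}
|D^kH(z+h\nu)|&\leq C_kh^{-m-k},&&z\in X,\\
|D^kH(z+h\nu)|&\leq C_k,&&z\in X\setminus U .
\end{aligned}
\end{equation}
On the other hand, there are arbitrarily small $h$ with
\begin{equation}\label{lower}
|D^kH(Q+h\nu)|\geq h^{1-k}.
\end{equation}
Indeed, otherwise the function $f(h)=H(Q+h\nu)$ would satisfy
$|f^{(k)}(s)|\leq Cs^{1-k}$ on $(0,h_0]$. The remainder
$\int_{h_0}^h(h-s)^{k-1}f^{(k)}(s)\,ds/(k-1)!$ in Taylor's formula
would then be bounded, and so would $f$. For $h$ as in \eqref{lower},
put
\[
\lambda(z)=\max\left\{-1,\
\frac{\log|D^kH(z+h\nu)|-\log C_k}{(m+k)\log(1/h)}-1\right\}.
\]
This function is continuous and plurisubharmonic near $X$. By
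\eqref{upper}, $\lambda\leq0$ on $X$ and $\lambda=-1$ on
$X\setminus U$. By \eqref{lower},
\[
\lambda(Q)\geq-\frac{m+1}{m+k}-\frac{\log C_k}{(m+k)\log(1/h)} .
\]
Since $m$ does not depend on $k$, the right hand side is at least
$-\varepsilon$ if we choose first $k$ large and then $h$ small. This
proves Lemma \ref{peak}.

\medskip

Peak functions of this kind give property (P) by a standard argument
(compare \cite{S2}). We may assume that $X$ has diameter at most $1$
and that $\varepsilon<1$. With $\lambda=\lambda_Q$ from the lemma, the
function $\psi_Q=|z-Q|^2-|z|^2+\lambda_Q$ is plurisubharmonic near
$X$. Moreover, $\psi_Q+|z|^2$ is at most $\varepsilon$ on $X$ and at
least $-2\varepsilon$ near $Q$. Take the maximum of finitely many
$\psi_Q$ and mollify. The result is a smooth plurisubharmonic function
$\psi$ with $|\psi+|z|^2|\leq3\varepsilon$ near $X$. The function
$(\psi+|z|^2+3\varepsilon)/(6\varepsilon)$ has values in $[0,1]$ and
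Hessian at least $1/(6\varepsilon)$. So $X$ has property (P). Because
property (P) is local (\cite{S2}), we conclude that (iv) implies (i).

\medskip

Corollary \ref{cor} follows from what has been proved so far. Under
(a), the canonical solution $\db^*N\alpha$ is smooth wherever $\alpha$
is, so that (iii) holds with $V=b\D$. Under (b), take $\chi$ as above
and let $H$ be the Bergman projection of $\chi F$. Then $H$ is smooth
at all points of $b\D\setminus U$. Also $H-F$ is the projection of
$(\chi-1)F$, so it is smooth at $Q$. As $H\in A(\D)$, we have
$|H|\leq C\delta^{-n}$, and (iv) holds. Finally, (c) implies (b). In
each case $b\D$ has property (P), and $N$ is compact by \cite{C84}.

\medskip

It remains to show that (i) implies (ii). We arrange the argument so
that it also gives Theorem \ref{sharp}(a). Let either $\gamma_k=1/k$
for all $k\geq1$, or $\gamma_k=0$ for all $k\geq1$, and set
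$\X=\bigcap_kL^2_{\gamma_k}$. Thus $\X$ is $L^{2-}$ in the first case
and $L^2(\D)$ in the second. In both cases, $\X$ is a Fr\'echet space
contained in every $L^2_{\gamma_k/2}$, and the norms of the spaces
$L^2_{\gamma_k}$ are nondecreasing in $k$. Consider the following
condition.
\begin{itemize}
\item[$(*)$] For every $Q\in V$, every neighborhood $U$ of $Q$, and
every $k$, there is a plurisubharmonic function $\lambda$ on $\D$ such
that $-1\leq\lambda\leq0$, $\lambda=-1$ outside $U$, and
$\delta^{\,2k\lambda+\gamma_k/2}$ is bounded near $Q$.
\end{itemize}

\begin{proposition}\label{solve}
Assume $(*)$. For every $\db$-closed $\alpha\in L^2_{(0,1)}(\D)$,
there is $u\in\X$ with $\db u=\alpha$ that is smooth at every point of
$V$ at which $\alpha$ is smooth.
\end{proposition}

We first check that (i) implies $(*)$ with $\gamma_k=1/k$. Choose $d$
so small that $\overline{B(Q,d)}\subset U$ and
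$X=\overline{B(Q,d)}\cap b\D\subset V$. Let $\psi$ be given by
property (P) of $X$, with constant $M$. The function
\[
\mu=2d^{-2}\big((\psi-1)/M-|z-Q|^2\big)
\]
is plurisubharmonic on $B(Q,d)\cap S_h$ for some $h>0$. It is
nonpositive, and less than $-1$ where $|z-Q|>d/\sqrt2$. Choose $A$ so
that $A\rho\leq-1$ where $\delta\geq h/2$. Define
$\lambda=\max\{\mu+A\rho,-1\}$ on $B(Q,d)\cap S_h$, and $\lambda=-1$
elsewhere in $\D$. Then $\lambda$ is plurisubharmonic, and
$\liminf_{z\to Q}\lambda(z)\geq-2/(d^2M)$. For large $M$ we have
$\lambda\geq-1/(4k^2)$ near $Q$, which gives $(*)$. Theorem \ref{main}
is thereby reduced to Proposition \ref{solve}.

The proposition will be proved by solving $\db$ with a weight
$\delta^{b(z)}$ whose exponent varies from point to point.

\begin{lemma}\label{weight}
Let $b$ be a bounded nonnegative plurisubharmonic function on $\D$. If
$f$ is a $\db$-closed $(0,1)$-form with
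$\int_\D|f|^2\delta^b<\infty$, then there is $v$ with $\db v=f$ and
$\int_\D|v|^2\delta^b<\infty$.
\end{lemma}

The function $\Phi(x,y)=\sup_{\tau\geq0}(\tau x+e^{\eta\tau}y)$ is
finite on $\mathbb{R}\times(-\infty,0)$, convex, and nondecreasing in
each variable. So $\varphi=\Phi(b,\rho)$ is plurisubharmonic. Put
$t=-\eta^{-1}\log(-\rho)$; then $t\geq0$ and $t=\log(1/\delta)+O(1)$.
Substituting $\tau=t+s$ gives
\[
\varphi=bt+\sup_{s\geq-t}\,(sb-e^{\eta s}).
\]
The supremum is at least $-1$, and it is bounded above because $b$ is
bounded and nonnegative. Therefore $e^{-\varphi}$ is comparable to
$\delta^b$. The lemma now follows from H\"ormander's theorem
(\cite{H}), which solves $\db$ in $L^2(\D,e^{-\varphi})$ for every
plurisubharmonic $\varphi$.

\medskip

Near a boundary point, choose unitary affine coordinates
$(z',z_n=x+iy)$ centered at the point, such that the positive $x$-axis
is the inner normal. By a \emph{box} we mean a set
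$\Pi=\{|z'|<a,\ |x|<a,\ |y|<a\}$, with $a$ so small that
\[
\D\cap\Pi=\{z\in\Pi:x>\phi(z',y)\},\qquad|\phi|<a/4,
\]
and $\delta$ is comparable to $x-\phi$ on $\D\cap\Pi$. We will use
three elementary facts. In the first two, $\gamma\geq0$,
$Q\in b\D\cap\Pi$, and $f$ is a function that is $C^\infty$ in $\D$
near $Q$. We write $\partial^\beta$ for derivatives in the real
variables.
\begin{itemize}
\item[(E1)] If $f\in L^2_\gamma$ near $Q$ and $\db f$ is smooth at
$Q$, then $\partial^\beta f\in L^2_{\gamma+2|\beta|}$ near $Q$ for
every $\beta$.
\item[(E2)] If $\partial_xf\in L^2_{\gamma+2}$ near $Q$, then
$f\in L^2_\gamma$ near $Q$.
\item[(E3)] Set $f^h(z)=f(z',z_n+h)$, $h>0$. If $f$ belongs to
$L^2_\gamma$, or to the Sobolev space $W^j$, near every point of a
compact set $K\subset\Db\cap\Pi$, then $f^h\to f$ in the same norm
near $K$ as $h\to0$.
\end{itemize}
For (E1), apply the interior elliptic estimate for $\db$ on the balls
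of a Whitney cover of $\D$, and sum. For (E2), apply Hardy's
inequality
\[
\int_0^\ell|f|^2s^\gamma\,ds\leq
C\Big(\int_0^\ell|f'|^2s^{\gamma+2}\,ds+|f(\ell)|^2\Big)
\]
on short segments parallel to the $x$-axis. In (E3), the case of $W^j$
is the continuity of translation in $L^2$. The weighted case follows
from the density of compactly supported functions, since
$\delta(z',z_n+h)\geq c\,\delta(z)$ makes the translations uniformly
bounded. Note also that if $f$ is holomorphic on $\D\cap\Pi$, then
$f^h$ is smooth up to the boundary on any given smaller box, for $h$
small.

The next lemma is the main step. It replaces a cut off function by a
holomorphic one with the same singularities, except close to the set
where the cutoff created new singularities in the $\db$-equation.

\begin{lemma}\label{local}
Assume $(*)$. Let $B$ be a ball whose closure lies in a box $\Pi$,
with $\overline B\cap b\D\subset V$. Let $u\in\X$, and assume that
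$\db u$ is smooth at every point of $\overline B\cap\Db$. Let
$\chi\in C_0^\infty(B)$ and $g=\chi u$. Denote by $\Sigma$ the
singular support of $\db g$, and let $S\subset B$ be a compact
neighborhood of $\Sigma$. Then there is a sequence of holomorphic
functions $H^{(i)}\in\X$ such that
\begin{itemize}
\item[(i)] $g-H^{(i)}$ is smooth at every point of $\Db\setminus S$;
\item[(ii)] $H^{(i)}\to0$ in $\X$, and in $C^\infty$ on compact
subsets of $\Db\setminus\overline B$.
\end{itemize}
\end{lemma}

By interior ellipticity, $g$ is $C^\infty$ in $\D$, so that $\Sigma$
is a compact subset of $V$. We begin by finding, for each $k\geq1$, a
function $w_k$ on $\D\cap\Pi$ with $\db w_k=\db g$ such that
\begin{equation}\label{wk}
\begin{aligned}
&w_k\in L^2_{\gamma_k}&&\text{near every point of }\Db\cap\Pi,\\
&w_k\in W^{k-1}&&\text{near every point of }(\Db\cap\Pi)\setminus S .
\end{aligned}
\end{equation}
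Weighted estimates alone cannot give the second property. We therefore
differentiate the equation $k$ times, solve with a weight, and
integrate back.

Apply $(*)$ at the points of $\Sigma$, with $U$ the interior of $S$,
and take the maximum of finitely many of the resulting functions. (If
$\Sigma$ is empty, take the constant $-1$.) This gives a
plurisubharmonic $\lambda$ with $-1\leq\lambda\leq0$, equal to $-1$
outside $S$, such that $\delta^{2k\lambda+\gamma_k/2}$ is bounded near
$\Sigma$. Set
\[
b=2k(1+\lambda)+\gamma_k,\qquad
f=\partial_x^k\db g=\partial_x^k(u\db\chi+\chi\db u).
\]
The form $f$ is $\db$-closed on $\D$. By (E1) applied to $u$, it
belongs to $L^2_{2k+\gamma_k/2}$. Near $\Sigma$ we have
\[
\delta^b=\delta^{2k+\gamma_k/2}\,\delta^{2k\lambda+\gamma_k/2}
\leq C\delta^{2k+\gamma_k/2},
\]
while away from $\Sigma$ both $f$ and $\delta^b$ are bounded. Hence
$\int_\D|f|^2\delta^b<\infty$, and Lemma \ref{weight} gives $v$ with
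$\db v=f$ and $\int_\D|v|^2\delta^b<\infty$. We have
$b\leq2k+\gamma_k$ everywhere and $b=\gamma_k\leq1$ outside $S$.
Consequently,
\begin{equation}\label{vk}
v\in L^2_{2k+\gamma_k},\qquad
v\in L^2_2\ \text{ near every point of }\Db\setminus S .
\end{equation}

The function $G=\partial_x^kg-v$ is holomorphic on $\D$. The slices of
$\D\cap\Pi$ on which $z'$ is constant are simply connected and contain
the point $z_n=a/2$. We may thus define a holomorphic function on
$\D\cap\Pi$ by
\[
G_k(z)=\frac{1}{(k-1)!}\int_{a/2}^{z_n}(z_n-\zeta)^{k-1}
G(z',\zeta)\,d\zeta .
\]
It satisfies $\partial_x^kG_k=G$. Put $w_k=g-G_k$. Then $w_k$ is
$C^\infty$ in $\D\cap\Pi$, and
\[
\db w_k=\db g,\qquad\partial_x^kw_k=v .
\]
The first line of \eqref{wk} follows from \eqref{vk} by $k$
applications of (E2). Now let $Q\in(b\D\cap\Pi)\setminus S$. The form
$\db v=f$ is smooth at $Q$. So by \eqref{vk} and (E1), we have near
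$Q$
\[
\partial_x^k\partial^\beta w_k=\partial^\beta v\in L^2_{2+2|\beta|}
\subset L^2_{2k},\qquad|\beta|\leq k-1 .
\]
Using (E2) $k$ times shows that $\partial^\beta w_k\in L^2$ near $Q$.
This proves \eqref{wk}.

Next, we pass from finite to infinite smoothness by the Mittag-Leffler
procedure familiar from Kohn's theorem on global solvability
(\cite{K73}; \cite{CS}, section 6.1). Fix a smaller box
$\Pi'\subset\subset\Pi$ containing $\overline B$, and an exhaustion of
the open set $\Pi'\setminus S$ by compact sets $K_k$. The differences
$D_k=w_{k+1}-w_k$ are holomorphic and satisfy \eqref{wk}. By (E3),
there are $h_k>0$ such that $D_k-D_k^{h_k}$ has norm at most $2^{-k}$
both in $L^2_{\gamma_k}$ on $\D\cap\Pi'$ and in $W^{k-1}$ on the part
of $\D$ in a neighborhood of $K_k$. Define
\[
w=w_1+\sum_{j\geq1}\big(D_j-D_j^{h_j}\big)
=w_k-\sum_{j<k}D_j^{h_j}+\sum_{j\geq k}\big(D_j-D_j^{h_j}\big).
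\]
The second expression holds for every $k$, and the functions
$D_j^{h_j}$ are smooth up to the boundary. Therefore $w$ belongs to
every $L^2_{\gamma_k}$ on $\D\cap\Pi'$, and $w$ is smooth at every
point of $(\Db\cap\Pi')\setminus S$. Since $\db w=\db g$, the function
$H_0=g-w$ is holomorphic on $\D\cap\Pi'$. Outside $\overline B$ it
equals $-w$, so it is smooth up to the boundary there.

Finally, we make $H_0$ small and global. Choose
$\theta\in C_0^\infty(\Pi')$ equal to $1$ near $\overline B$, and set
$R_i=H_0-H_0^{1/i}$ for $i$ large. By (E3), $\theta R_i\to0$ in $\X$
and in $C^\infty$ on compact subsets of $\Db\setminus\overline B$. In
particular, the $\db$-closed forms $\db(\theta R_i)=R_i\db\theta$ tend
to zero in $C^\infty_{(0,1)}(\Db)$. By Kohn's theorem (\cite{CS},
Theorem 6.1.1), $\db$ maps $C^\infty(\Db)$ onto the space of
$\db$-closed forms in $C^\infty_{(0,1)}(\Db)$. The open mapping
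theorem for Fr\'echet spaces then gives $c_i\to0$ in $C^\infty(\Db)$
with $\db c_i=R_i\db\theta$. The functions
\[
H^{(i)}=\theta R_i-c_i
\]
are holomorphic on $\D$ and satisfy (ii). Near $\overline B$ we have
$g-H^{(i)}=w+H_0^{1/i}+c_i$, and outside $\overline B$ we have $g=0$.
This gives (i) and completes the proof of Lemma \ref{local}.

\medskip

We now prove Proposition \ref{solve}. Let $V_0$ be the open set of
points of $V$ at which $\alpha$ is smooth. Choose an open set
$O\subset\C^n$ with $O\cap b\D=V_0$ such that $\alpha$ is smooth at
every point of $O\cap\Db$. Then choose balls
\[
B_j'\subset\subset B_j\subset\subset B_j''\subset O,\qquad
j=1,2,\dots,
\]
such that the $B_j'$ cover $V_0$, each $\overline{B_j}$ lies in a box,
and the family $\{B_j''\}$ is locally finite in $O$. (If finitely many
balls suffice, the construction below terminates.) Let $A_0$ be empty,
and set $A_j=b\D\cap(\overline{B_1'}\cup\dots\cup\overline{B_j'})$.

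Start with any solution $u_0\in L^2(\D)$ of $\db u_0=\alpha$. Suppose
that $u_{j-1}\in\X$ is a solution that is smooth at the points of
$A_{j-1}$. Choose $\chi\in C_0^\infty(B_j)$ equal to $1$ near
$\overline{B_j'}$, and put $g=\chi u_{j-1}$. Because
$\db g=u_{j-1}\db\chi+\chi\alpha$, the singular support $\Sigma$ of
$\db g$ is contained both in the support of $d\chi$ and in the
singular support of $u_{j-1}$. It is therefore disjoint from $A_j$.
Apply Lemma \ref{local} with a set $S$ that is also disjoint from
$A_j$. We obtain a holomorphic function $H_j\in\X$ such that $g-H_j$
is smooth at the points of $A_j$, and
\begin{equation}\label{small}
\|H_j\|_{L^2_{\gamma_j}}+\|H_j\|_{C^j(\Db\setminus B_j'')}
\leq2^{-j}.
\end{equation}
Set
\[
u_j=u_{j-1}-H_j=(1-\chi)u_{j-1}+(g-H_j).
\]
The first term on the right vanishes near $\overline{B_j'}$ and is
smooth at the points of $A_{j-1}$. So $u_j$ is a solution that is
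smooth at the points of $A_j$.

By \eqref{small}, $u=u_0-\sum_jH_j$ converges in $\X$, and
$\db u=\alpha$. Given $Q\in V_0$, choose $j$ so large that $Q\in A_j$
and that some neighborhood of $Q$ misses $B_i''$ for all $i>j$. In
this neighborhood, $\sum_{i>j}H_i$ converges in $C^\infty$ up to the
boundary, again by \eqref{small}. Hence $u=u_j-\sum_{i>j}H_i$ is
smooth at $Q$. The proofs of Proposition \ref{solve} and of Theorem
\ref{main} are now complete.

\section{Proof of Theorem \ref{sharp}}

In view of Proposition \ref{solve}, with $V=b\D$ and $\gamma_k=0$,
part (a) is a consequence of the following lemma. Indeed, its
conclusion says that $\delta^\lambda$ is bounded near $Q$, which is
condition $(*)$.

\begin{lemma}\label{loglog}
Assume the hypothesis of Theorem \ref{sharp}(a). For all $Q\in b\D$
and $d>0$, there is a plurisubharmonic function $\lambda$ on $\D$ with
$-1\leq\lambda\leq0$, $\lambda=-1$ outside $\overline{B(Q,d)}$, and
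$\lambda\geq-C/\log(1/\delta)$ near $Q$.
\end{lemma}

As in \cite{C84}, we exponentiate in order to control the gradient by
the Hessian. The function $\Psi=e^{\psi_h-1}$ has values in $[1/e,1]$
and satisfies
\[
L_\Psi(W,\overline W)\geq e^{-1}M(h)|W|^2+|W(\Psi)|^2
\quad\text{on }S_h .
\]
Fix a smooth function $f$ on $\C^n$ that vanishes on $B(Q,d/2)$ and
equals $1$ outside $B(Q,d)$. Put
\[
a=\log\log(1/h),\qquad g=a(f-1)-\Psi/2,\qquad\mu_h=-2e^g .
\]
Since $|W(g)|^2\leq2a^2|W(f)|^2+|W(\Psi)|^2/2$, we have
\begin{align*}
\tfrac12e^{-g}L_{\mu_h}(W,\overline W)
&=-L_g(W,\overline W)-|W(g)|^2\\
&\geq\Big(\frac{M(h)}{2e}-Ca-Ca^2\Big)|W|^2,
\end{align*}
where $C$ depends only on $f$. By assumption $M(h)/a^2\to\infty$, so
$\mu_h$ is plurisubharmonic on $S_h$ for $h<h_0$. It is negative, it
is at most $-2e^{-1/2}<-1$ outside $B(Q,d)$, and it is at least
$-2e^{-a}=-2/\log(1/h)$ on $B(Q,d/2)$.

Choose $A$, independent of $h$, such that $Ah^{-\eta}\rho\leq-1$ where
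$\delta\geq h/2$. The function
$\lambda_h=\max\{\mu_h+Ah^{-\eta}\rho,-1\}$ on $S_h$, extended by
$-1$, is plurisubharmonic on $\D$. Let $\lambda$ be the upper
semicontinuous regularization of $\sup_{h<h_0}\lambda_h$. It is
plurisubharmonic, has values in $[-1,0]$, and equals $-1$ outside
$\overline{B(Q,d)}$. For $z\in\D$ near $Q$, the choice
$h=\delta(z)^{1/2}$ gives
\[
\lambda(z)\geq-\frac{4}{\log(1/\delta(z))}-C\delta(z)^{\eta/2}.
\]
This proves Lemma \ref{loglog}, and with it part (a).

\medskip

For part (b), denote the coordinates in $\C^2$ by $(z,w)$, with
$z=x+iy$. Let $f_1$ and $f_2$ be smooth even convex functions on
$\mathbb{R}$ such that
\begin{gather*}
f_1(x)=\exp(-e^{1/|x|})\ \text{ near }0,\qquad
f_1''(x)>0\ \text{ for }x\neq0,\\
f_2=0\ \text{ on }[-1,1],\qquad f_2''(y)>0\ \text{ for }|y|>1 .
\end{gather*}
This is possible because $f_1''/f_1\to\infty$ as $x\to0$. Set
\[
\sigma=|w|^2+f_1(x)+f_2(y)-1,\qquad\D=\{\sigma<0\}.
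\]
Then $\D$ is a smooth bounded convex domain.

We first construct the functions $\psi_h$. Define $r$ by
$f_1(r)=h^{1/2}$, so that $1/r=\log(\frac12\log(1/h))$. For small $h$,
we have $f_1''(x)\geq h^{1/2}$ when $|x|\geq r$ and $x$ stays in a
fixed bounded interval. Choose $\beta\in C_0^\infty(\mathbb{R})$ with
$\beta\geq0$ and $\beta(x)=x^2$ on $[-1,1]$. On the two-sided
$h$-neighborhood of $b\D$ we have $|\sigma|\leq Ch$. There, the
function $e^{\sigma/h}+\beta(x/r)$ is bounded independently of $h$,
and its Hessian is at least
\[
\Big(\frac{c}{h}f_1''(x)+\frac{\beta''(x/r)}{4r^2}\Big)|W_1|^2
+\frac ch|W_2|^2\geq\frac{|W|^2}{2r^2}
\]
for small $h$. To check the last inequality, use $\beta''=2$ when
$|x|\leq r$, and $h^{-1/2}\gg r^{-2}$ when $|x|\geq r$. After division
by a constant, these functions show that $b\D$ has property (P) and
that one can take $M(h)=c(\log\log(1/h))^2$.

It remains to exhibit a form that has no square integrable primitive
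with the same singular support. The monomials $w^m$ are orthogonal in
$L^2(\D)$, and $\|w^m\|^2\leq C/m$. Hence
\[
F=\sum_{m\geq2}\frac{w^m}{\log m}\in A(\D).
\]
Let $d=1/20$. Choose a smooth function $\chi(y)$ equal to $1$ for
$|y|\leq d$ and to $0$ for $|y|\geq2d$, and set $\alpha=F\db\chi$.
Suppose that $u\in L^2(\D)$ solves $\db u=\alpha$ and is smooth
wherever $\alpha$ is. Then $H=\chi F-u$ belongs to $A(\D)$. Moreover,
$H-F$ is smooth up to the boundary where $|y|<d$, and $H$ is smooth up
to the boundary where $|y|>2d$. Expand $H=\sum_mH_m(z)w^m$, with $H_m$
holomorphic. For large $m$, let $r_m=1/\log\log m$, so that
$f_1(r_m)=1/m$. On the rectangle $T_m=\{|x|<r_m,\ |y|<1\}$, the
function $(1-f_1-f_2)^{m+1}$ is bounded below independently of $m$.
Since
\[
\|H\|^2=\sum_m\frac{\pi}{m+1}\int_{\{f_1+f_2<1\}}
|H_m|^2(1-f_1-f_2)^{m+1}\,dx\,dy<\infty
\]
and $\sum1/m$ diverges, there are infinitely many $m$ with
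$\int_{T_m}|H_m|^2\leq1$. For such $m$, the submean value property
gives
\begin{equation}\label{rect}
|H_m|\leq C/r_m\quad\text{on}\quad
T_m'=\{|x|\leq r_m/2,\ |y|\leq3d\}.
\end{equation}
The numbers $H_m(z)(1-f_1-f_2)^{m/2}$ are the Fourier coefficients of
$H$ on the circle in $b\D$ over $z$, wherever $H$ is smooth up to the
boundary. The same applies to $H-F$. Therefore
\begin{equation}\label{ends}
H_m(0)=\frac1{\log m}+O(1/m),\qquad
|H_m|\leq\frac Cm\ \text{ on }T_m'\cap\{|y|=3d\}.
\end{equation}
The harmonic function
\[
\omega=\frac{\cos(\pi x/r_m)\cosh(\pi y/r_m)}{\cosh(3\pi d/r_m)}
\]
vanishes on the vertical sides of $T_m'$ and is at most $1$ on the
horizontal ones. By \eqref{rect}, \eqref{ends}, and the maximum
principle, $\log|H_m|\leq\log(C/r_m)-\omega\log m$ on $T_m'$. Because
$3\pi d<1/2$, we have
\[
\omega(0)\geq e^{-3\pi d/r_m}\geq(\log m)^{-1/2}.
\]
It follows that for infinitely many $m$,
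\[
|H_m(0)|\leq C(\log\log m)\,e^{-(\log m)^{1/2}} .
\]
This contradicts the first relation in \eqref{ends}, and the proof of
Theorem \ref{sharp} is complete.

\begin{thebibliography}{99}
\bibitem{M} P. Matheos, \emph{A Hartogs domain with no analytic discs
in the boundary for which the $\db$-Neumann problem is not compact},
preprint, 1997; see also \cite{FS01}.
\end{thebibliography}

\end{document}
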